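# Disappearance of mixed type eigenfunctions in convex plane billiards

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the high-lying eigenfunctions of smooth convex plane billiards, including the conformal image of the disk for which Li and Robnik (1995) saw numerically that mixed type states die out. The table is arbitrary and fixed, so its classical dynamics is not altered, and the wall carries the Robin condition $\partial_nu+\sigma u=0$. For almost every smooth $\sigma$ we prove the following.

(1) At wavenumber $k$, every eigenfunction is $O(k^{-\infty})$ on one of the two sides of any band of rotational KAM tori, or of convex tori in a bouncing ball island. There is no exceptional subsequence.

(2) A semiclassical measure which charges these tori is the invariant measure of a single torus and its time reverse. The fraction of such states equals the phase space fraction of the tori, and each zone between two tori carries its own share.

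(3) A state with mass in any other KAM island has none on the orbits that reflect outside the part of the wall which the island reaches.

For the Dirichlet condition and almost every shape we prove (3), and we prove (1) and (2) for the bouncing ball island within an explicit sector. The rotational tori of the Dirichlet problem remain open.

PACS numbers: 05.45.Mt, 03.65.Sq, 02.30.Jr

## 1 Introduction

Percival (1973) proposed that the eigenstates of a system with divided phase space fall into a regular and an irregular class. In the sharper form going back to Berry (1977), each Wigner function condenses on one classical invariant object. This picture underlies the level statistics of Berry and Robnik (1984). For ergodic billiards it is a theorem for almost all states (Gérard and Leichtnam 1993, Zelditch and Zworski 1996).

For mixed dynamics the evidence is mostly numerical. Li and Robnik (1995) inspected about 100 states near the 200,000th level of the billiard of Robnik (1983) at $\lambda=0.15$. They concluded that states living on both regular and chaotic regions disappear in the limit. Lozej *et al* (2022) measured a power law for the fraction of such states in lemon billiards.

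The rigorous results are more limited. KAM tori carry quasimodes (Colin de Verdière 1977, Lazutkin 1993), but a true eigenfunction may combine a quasimode with any other state of nearly the same energy. Most eigenfunctions are uniform on a given ergodic component, but with an undetermined weight (Rivière 2013, Galkowski 2014). Hassell (2010) introduced the method of varying a parameter to control such coincidences. With it Gomes (2018) proved Percival's conjecture, up to a set of states of density zero, for almost every mushroom billiard, where the regular part is exactly solvable. For KAM Hamiltonians with two freedoms, Gomes and Hassell (2022) showed that for almost every parameter value almost every torus receives *positive* mass from some sequence of eigenfunctions. This does not exclude mixing. Li and Zworski (2026) obtained a sequence of true bouncing ball modes in almost every stretched stadium. We know of no published proof that mixed states disappear in a smooth non-integrable billiard.

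In the present paper we give such a proof. It applies to every smooth table of positive curvature, however far from integrable, and needs no information on the chaotic regions. It yields full rather than positive mass, and it covers all eigenfunctions. The price is that the Robin coefficient is chosen at random.

The mechanism is as follows. An eigenfunction that straddles a KAM curve can be cut into two pieces, each almost an eigenfunction with the same energy. For a typical wall the two pieces must have the same intensity along the wall. The identity of Rellich (1940) then gives them the same mean square tangential momentum. This is impossible, because at every point of the wall the tangential momentum of one piece lies below the curve and that of the other lies above it.

The first step uses a transfer operator (Bogomolny 1992) and its normal form near an invariant circle, as in the Robin quasimodes of Popov and Topalov (2012). The second is a form of Hassell's method, close to the cluster estimate of Dietlein and Elgart (2021). We have not found the last step in the literature. Han (2026) treats a related question, the recovery of an invariant measure from its density in the interior.

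Section 2 contains the setting and two lemmas, and section 3 the theorems. The second lemma is proved in section 4.

## 2 The billiard system and the analytical technique

Let $\Omega$ be a bounded convex domain containing the origin, with $C^\infty$ boundary of positive curvature. The main example is the image of the unit disk under $z\mapsto z+\lambda z^2$, $0\le\lambda<1/4$. We write $x(s)$ for the boundary point with arclength $s$, $n(s)$ for the outer normal, and $p=x\cdot n>0$. The bounce map $B$ acts on the annulus $\mathbb A=\{(s,\xi):|\xi|<1\}$, where $\xi$ is the tangential velocity. We identify $B$-invariant sets with invariant sets of the flow, and $\mu_L$ denotes the normalized Liouville measure.

A *Diophantine curve* is a smooth embedded closed curve $C\subset\mathbb A$, with disjoint iterates $C,\dots,B^{r-1}C$, on which $B^r$ is smoothly conjugate to a Diophantine rotation. We use three further notions.

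- A *cell* is an invariant open set $D$ with compact closure in $\mathbb A$, bounded by finitely many disjoint Diophantine curves, each having $D$ on exactly one side. Its *shadow* ${\rm Sh}(D)$ is the projection of $\bar D$ to the wall.
- A *lens* is a cell of the form $\{|\xi|<a(s)\}$, with $a\ge0$ continuous.
- A *nest* is a family of lenses, totally ordered by the relation $\bar D\subset D'$, in which each $D$ is the union of the smaller members and $\bar D$ is the intersection of the larger ones. We also require $\partial D$ to consist of the iterates of one curve and their time reverses. It then carries a unique flow-invariant probability measure $\mu_D$ symmetric under time reversal.

A rotational Diophantine curve is a graph (Birkhoff 1922). It is disjoint from its time reverse, which has a different rotation number, so the two bound a lens. Distinct such curves are disjoint. By the Birkhoff normal form and the twist theorem of Moser (1962), each is a limit of others from both sides. Hence *all the rotational Diophantine curves form one nest*. They accumulate at $|\xi|=1$ and include compact families of positive measure (Lazutkin 1973, Douady 1982). In the same way, the small convex KAM curves around a non-resonant elliptic two-periodic orbit with non-zero twist form a nest.

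We consider $\Delta u+k^2u=0$ in two ensembles. In both, the $t_i$ are independent and uniform on $[-1,1]$. The $f_i$ are smooth real functions with $\sum_i\|f_i\|_{C^r}<\infty$ for all $r$, and their span is dense in the continuous functions. They may be as small as we please.

**(R)** The table is fixed, and $\partial_nu+\sigma u=0$ with $\sigma=\sigma_0+\sum t_if_i$. Here $\sigma_0$ is any smooth real function.

**(D)** The condition is $u=0$, and the table has support function $H_0+\sum t_if_i$. Here $H_0$ belongs to any given table, and the $f_i$ are so small that the curvature stays positive for $|t_i|\le2$.

Put $h=1/k$. Let $V_k$ be the span of the eigenfunctions with eigenvalues in $[k^2-k^{-13},k^2+k^{-13}]$. The boundary function of $v\in V_k$ is
$$\varphi_v=v|_{\partial\Omega}\ \text{ in (R)},\qquad \varphi_v=h\,\partial_nv\ \text{ in (D)}.$$
It satisfies $\|\varphi_v\|\le Ck\|v\|$. A symbol $\chi(s,\xi)$ also stands for the operator $\chi(s,hD_s)$, and we use the standard semiclassical calculus (Zworski 2012). For unit vectors $v\in V_k$, Rellich's identity reads
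$$\int p\,\big(|\varphi_v|^2-|h\partial_s\varphi_v|^2\big)\,ds=2+o(1)+O(h^2\|\varphi_v\|^2)\quad\text{in (R)},\tag{1}$$
$$\int p\,|\varphi_v|^2\,ds=2+o(1)\quad\text{in (D)}.\tag{2}$$

We need two standard facts about sequences of such unit vectors (Gérard and Leichtnam 1993, Burq 2005). They rest on commutator identities which only require $(h^2\Delta+1)v=o(h)$.

**(F1)** The functions $\varphi_v$ are microlocally bounded in $L^2$ on compact subsets of $\mathbb A$. Along a subsequence, $v$ has a Wigner measure $\mu$ of total mass one and $\varphi_v$ has a Wigner measure $\rho$ on $\mathbb A$. The flux $d\nu=\frac14(1-\xi^2)^{\pm1/2}d\rho$, with $+$ in (R) and $-$ in (D), is $B$-invariant. Apart from rays gliding along the wall, $\mu$ is $\nu$ times the length measure on the chords.

**(F2)** In (D) the Wigner measure of $\varphi_v$ loses no mass at infinity and lives on $|\xi|\le1$. On each circle $\xi=\pm1$ it is a constant multiple of the curvature times $ds$.

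A chord from $x$ to $x'$ with direction $e$ has length $e\cdot(x'-x)$. A reflection decreases $e\cdot x$ by $2p\sqrt{1-\xi^2}$. So for a compact invariant set $K\subset\mathbb A$,
$$\mu(K)=\tfrac12\int_K p\,(1-\xi^2)\,d\rho\ \text{ in (R)},\qquad \mu(K)=\tfrac12\int_Kp\,d\rho\ \text{ in (D)}.\tag{3}$$
A *semiclassical measure* is the measure $\mu$ of a sequence of eigenfunctions.

**Lemma 1.** *In either ensemble the following holds with probability one. Let $v,w\in V_k$ be unit vectors, with $k\to\infty$ and $\|\varphi_v\|$ bounded. Then $\|\varphi_w\|$ is bounded, and $(|\varphi_v|^2-|\varphi_w|^2)\,ds\to0$ weakly.*

*Proof.* Vary one coordinate $t=t_i$ and freeze the others. In (D), transport the problem unitarily to a fixed domain by diffeomorphisms depending smoothly on $t$. After adding a constant we have positive quadratic forms $Q_t$ on a common domain. They satisfy $|\dot Q_t|+|\ddot Q_t|\le CQ_t$, and their eigenvalues satisfy $E_j(t)\asymp j$.

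Let $S_J(t)=E_1+\dots+E_J$. It is the minimum of $\sum Q_t(v_j)$ over orthonormal $J$-frames, and its Lipschitz constant is $O(J^2)$. Put $\tau=4J^{-5}$ and
$$d_J(t)=2S_J(t)-S_J(t+\tau)-S_J(t-\tau)+C_1J^2\tau^2 .$$
Using the eigenvectors $u_1,\dots,u_J$ of $Q_t$ as a trial frame gives $d_J\ge0$, if $C_1$ is large. The integral of the second difference telescopes, so $\int_{-1}^1d_J\,dt\le CJ^2\tau^2$.

Consider the span of those $u_j$, $j\ge J$, with $E_j\le E_J+J^{-6}$. Suppose it contains unit vectors with $\dot Q_t(v)-\dot Q_t(w)\ge J^{-1}$. Use the frame $(u_1,\dots,u_{J-1},w)$ at $t+\tau$ and the frame $(u_1,\dots,u_{J-1},v)$ at $t-\tau$. This gives
$$d_J(t)\ge\tau J^{-1}-2J^{-6}=2J^{-6}.$$
By Chebyshev's inequality, such $t$ form a set of measure $O(J^{-2})$. For large $k$ the space $V_k$ lies in one of these spans, with $J\asymp k^2$. By the Borel–Cantelli lemma, for almost every $t$ the oscillation of $\dot Q_t$ on the unit sphere of $V_k$ tends to zero.

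In (R) we have $\dot Q_t(v)=\int f_i|\varphi_v|^2ds$. In (D) the normal velocity of the wall is $f_i$, read as a function of the normal direction. Hadamard's formula then gives
$$\dot Q_t(v)=-k^2\int f_i|\varphi_v|^2ds+O\big(\|(\Delta+k^2)v\|\,\|v\|_{H^1}\big).$$
By Fubini's theorem, almost surely $\int f(|\varphi_v|^2-|\varphi_w|^2)\,ds\to0$ for every $f$ in the span of the $f_i$. This span contains a positive function and is dense, which gives both claims. ∎

The second lemma involves no randomness.

**Lemma 2.** *Let $D$ be a cell and let $N>0$. For each normalized eigenfunction $u$ with large eigenvalue $k^2$ there is $v\in V_k$ such that*
$$\|\chi(\varphi_u-\varphi_v)\|=O(h^N),\qquad \|(1-\chi')\varphi_v\|=O(h^N).$$
*This holds for every fixed $\chi\in C_c^\infty(D)$ and every fixed $\chi'\in C_c^\infty(\mathbb A)$ equal to 1 near $\bar D$. In (R) the second estimate also holds in $H^1$.*

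## 3 The classification of eigenstates

**Theorem 1.** *Fix any table. In the ensemble (R) the following statements hold with probability one.*

*(i) Let $D,D'$ be lenses with $\bar D\subset D'$. Let $\chi\in C_c^\infty(D)$, and let $\chi'\in C_c^\infty(\mathbb A)$ equal 1 near $\bar D'$. Then all normalized eigenfunctions satisfy*
$$\|\chi\varphi_u\|\;\|(1-\chi')\varphi_u\|=O(k^{-\infty}).\tag{4}$$

*(ii) Let $D$ be any cell, and let $\mu$ be a semiclassical measure with $\mu(D)>0$. Then $\mu$ gives no mass to the orbits having a reflection outside ${\rm Sh}(D)$.*

Thus, for any $M$, only finitely many states have weight above $k^{-M}$ on both sides. Part (ii) separates an island from every chaotic sea that reaches a part of the wall which the island does not.

*Proof.* We begin with a step valid in both ensembles and for any cell. Suppose $\|\chi\varphi_u\|\ge h^M$ along a sequence, with $\chi\in C_c^\infty(D)$. Take $v$ from Lemma 2 with $N=M+10$. Then $\|v\|\ge ch^{M+1}$, so we may normalize $v$ and keep the errors $o(1)$.

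By (F1), $\varphi_v$ is now bounded. Along a subsequence it has a Wigner measure $\rho_v$ carried by $\bar D$, with no loss of mass. Let $P$ be the projection of $\rho_v$ to the wall. It is non-zero by (1) or (2). Lemma 1 shows that for *every* sequence of unit vectors $w\in V_k$,
$$|\varphi_w|^2ds\to P,\qquad {\rm supp}\,P\subset{\rm Sh}(D).\tag{5}$$

For (ii), the hypothesis and (F1) give $\|\chi\varphi_u\|\ge c$ for some $\chi$. Take $w=u$ in (5). The flux of $u$ then vanishes outside the shadow, and its invariance proves the claim.

For (i), suppose that (4) fails. Since $\|\varphi_u\|\le Ck$, there is an $M$ such that both factors exceed $h^M$ along a sequence. Take $v$ as above. Let $v'$ be given by Lemma 2 for $D'$, and let $w$ be the normalization of $u-v'$. As before $\|u-v'\|\ge ch^{M+1}$, so the Wigner measure $\rho_w$ of $\varphi_w$ vanishes on $D'$.

Write $D=\{|\xi|<a\}$ and $D'=\{|\xi|<a'\}$. By (1) and (5),
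$$\lim\int p\,|h\partial_s\varphi_w|^2ds=\int p\,dP-2=\lim\int p\,|h\partial_s\varphi_v|^2ds=\int p\,\xi^2d\rho_v\le\int p\,a^2dP .$$
In particular $h\partial_s\varphi_w$ is bounded. Hence $\rho_w$, taken on all of $T^*\partial\Omega$, loses no mass at infinity and projects to $P$. It lives on $|\xi|\ge a'$, so
$$\lim\int p\,|h\partial_s\varphi_w|^2ds\ge\int p\,\xi^2d\rho_w\ge\int p\,a'^2dP .$$
But $a'>a$ on ${\rm Sh}(D)$ and $P\neq0$, which is a contradiction. ∎

We now deduce Percival's classification. Take a real orthonormal eigenbasis $u_j$, and let $\mu_j$ be the associated Husimi probability measures.

**Corollary.** *Suppose that (4) holds for all pairs in a nest.*

*(a) Let $K$ be a compact union of boundaries of members of the nest. Every semiclassical measure either vanishes on $K$ or equals $\mu_D$ for a single $\partial D\subset K$.*

*(b) Let $K$ be as in (a), or a closed zone $\bar D'\setminus D$, or a closed lens $\bar D$, with $D,D'$ in the nest. There is a set $R\subset\mathbb N$ of natural density $\mu_L(K)$ along which all limits of $\mu_j$ are carried by $K$. Moreover*
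$$\frac1N\sum_{j\le N,\ j\in R}\mu_j\to\mu_L|_K,\qquad \frac1N\sum_{j\le N,\ j\notin R}\mu_j\to\mu_L|_{K^c}.$$

*Proof.* Suppose $\mu(D)>0$ and $\bar D\subset D'$. By (4), the boundary functions are microlocalized in $\bar D'$ up to $O(h^\infty)$. By interpolation this also holds in $H^1$. Then (1), (2) and (3) give $\mu(\bar D')=1$. The nest property now shows that $\mu(D)$ and $\mu(\bar D)$ lie in $\{0,1\}$ for every member $D$.

Let $U$ be the union of the members of measure 0, and $F$ the intersection of the closures of the members of measure 1. Then $\mu$ is carried by $F\setminus U$. A member of measure 1 contains a smaller one of measure 1, so its boundary misses $F$. The boundary of a member of measure 0 lies in $U$, unless it is the largest such member. So if $\mu(K)>0$, a largest null member $D$ exists and $F\setminus U=\partial D$. The measure $\mu$ is invariant, and it is symmetric under time reversal because the $u_j$ are real. Thus $\mu=\mu_D$, which proves (a).

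In all the cases of (b), $\mu(K)\in\{0,1\}$ for every semiclassical measure. Choose continuous functions $0\le\chi_m\le1$ decreasing to $1_K$. Any limit point of $N^{-1}\sum_{j\le N}\delta_{\mu_j}$ is carried by semiclassical measures. By the local Weyl law its barycentre is $\mu_L$. Therefore
$$\limsup_N\frac1N\sum_{j\le N}{\rm dist}\big(\mu_j(\chi_m),\{0,1\}\big)\le\mu_L(\chi_m)-\mu_L(K),$$
and the right side tends to zero as $m\to\infty$.

Let $m=m(j)\to\infty$ slowly enough. Then $N^{-1}\sum_{j\le N}\chi_{m(j)}\mu_j\to\mu_L|_K$, and outside a set of density zero the numbers $\mu_j(\chi_{m(j)})$ approach $\{0,1\}$. Take for $R$ the remaining $j$ with $\mu_j(\chi_{m(j)})>1/2$. ∎

For the Dirichlet condition, (2) says nothing about $\xi^2$. A cubic identity can replace (1) on part of the wall. Regard $x$ and $n$ as complex numbers in some Cartesian frame, and put
$$b(s)={\rm Re}\,(\bar x\,n^3).$$

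**Theorem 2.** *In the ensemble (D), with probability one, statement (ii) of Theorem 1 holds for all cells. Statement (i) holds whenever $b>0$ on ${\rm Sh}(D)$ in some frame. Hence the Corollary holds for nests of such lenses.*

*Proof.* The proof of (ii) is unchanged. For (i), construct $v$, $w$ and $P$ as before.

The function $\bar xn^3$ either vanishes somewhere or has non-zero winding number. So $b$ is not everywhere positive, and $P$ vanishes on an open arc. By (F2), $\rho_w$ lives on $\mathbb A$ and projects to $P$. Every orbit beyond a Lazutkin curve close enough to $|\xi|=1$ meets that arc. Hence the fluxes of $v$ and $w$ have compact support in $\mathbb A$.

Along a chord with unit direction $e$, the quantity
$$\Phi=2\,{\rm Im}(\bar xe)\,{\rm Im}(e^2)={\rm Re}(xe)-{\rm Re}(\bar xe^3)$$
is constant. At a reflection with $\xi=\sin\phi$, the direction changes from $ne^{i\phi}$ to $-ne^{-i\phi}$. Since $\cos3\phi=(1-4\xi^2)\cos\phi$, the quantity $\Phi$ decreases by
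$$2\sqrt{1-\xi^2}\,\big[{\rm Re}(xn)-b+4b\,\xi^2\big].$$
The integral of this against an invariant flux is zero. For both $\rho=\rho_v$ and $\rho=\rho_w$ we obtain
$$4\int b\,\xi^2d\rho=\int\big(b-{\rm Re}(xn)\big)\,dP .$$
This contradicts
$$\int b\,\xi^2d\rho_v\le\int b\,a^2dP<\int b\,a'^2dP\le\int b\,\xi^2d\rho_w .\qquad∎$$

For the table $z+\lambda z^2$, the horizontal diameter has length 2 and end curvatures $\kappa_\pm=(1\pm4\lambda)/(1\pm2\lambda)^2$. Thus
$$(1-2\kappa_+)(1-2\kappa_-)=1-\Big(\frac{4\lambda}{1-4\lambda^2}\Big)^2,$$
and this orbit is elliptic for $0<\lambda<(\sqrt2-1)/2$, which includes $\lambda=0.15$. With the origin at its midpoint and $z=e^{it}$, the condition $b>0$ reads
$$\cos\big(2t+3\arg(1+2\lambda e^{it})-\arctan(2\lambda\sin t)\big)>0 .$$
It holds on two arcs around the ends of the diameter, which tend to quarter circles as $\lambda\to0$. It persists on compact subarcs under small changes of shape.

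## 4 Further analysis: cutting an eigenfunction along invariant curves

We now prove Lemma 2. The order $N$ is arbitrary, so we allow it to decrease from one step to the next. Inverses are microlocal, on a compact subset of $\mathbb A$ containing a neighbourhood of $\bar D$.

**Step 1: the transfer operator.** Let $\mathcal B=h(\partial_n+\sigma)$ in (R) and $\mathcal B=1$ in (D). For a function $\psi$ on the wall put
$$F_\psi(\zeta)=\int_{\partial\Omega}\mathcal B_y(e^{-i\zeta\cdot y})\,\psi\,ds,\qquad \mathcal F\psi(\vartheta)=k^{1/2}F_\psi\big(k\,e(\vartheta)\big),$$
where $e(\vartheta)=(\cos\vartheta,\sin\vartheta)$. Green's formula gives $\mathcal F\varphi_u=0$.

The operator $\mathcal F$ has phase $-e\cdot x(s)$, and amplitude $-ie\cdot n+h\sigma$ in (R) or $1$ in (D). It relates $(s,\xi)$ to the oriented lines through $x(s)$ whose direction has tangential component $\xi$. Points with $|\xi|\ge1$ are related at most to tangent lines.

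Over compact subsets of $\mathbb A$ we therefore have $\mathcal F=\mathcal F_a+\mathcal F_d$. These are elliptic Fourier integral operators, associated with the arriving and the departing line. The line departing from a point is the line arriving at its image under $B$. So $M=-\mathcal F_a^{-1}\mathcal F_d$ quantizes $B$, and near $\bar D$, modulo $O(h^\infty)$,
$$\mathcal F=\mathcal F_a(1-M),\qquad (1-M)\varphi_u=0.\tag{6}$$

**Step 2: a projection near one curve.** Let $C\subset\partial D$ have period $r$. Choose symplectic coordinates $(\theta,I)$ near $C$ in which $C=\{I=0\}$, $D=\{I>0\}$, and $B^r$ acts on $C$ by $\theta\mapsto\theta+\omega$.

Quantize these coordinates by a microlocally unitary Fourier integral operator $W$, as in Colin de Verdière (1977). It acts on the span of the functions $e_l=e^{il\theta}$, $l\in\mathbb Z+\tau$. The shift $\tau=\tau(h)\in[0,1)$ absorbs the action and the Maslov index of $C$. All estimates below are uniform in $\tau$.

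Since $B^r$ preserves area and $C$, it has a generating function $I(\theta-\omega)+I^2g(\theta,I)$ with $g$ periodic in $\theta$. Hence, near $I=0$, the operator $T=W^{-1}M^rW$ is given by
$$Te_l=e^{i\alpha(h)}e^{-il\omega}\,e^{ihl^2g(\theta,hl)}\,c(\theta,hl;h)\,e_l,\qquad c\sim\sum_j h^jc_j,\tag{7}$$
with $\alpha$ real.

We may take $c_0(\theta,0)>0$. Indeed, the leading amplitudes of $\mathcal F_a$ and $\mathcal F_d$ have constant argument. That of $W$ can be chosen with constant argument in each chart. Stationary phase adds only positive factors and locally constant phases.

Cut $c$ off to a range $|I|\le I_0$ with $I_0|\partial_\theta g|\le1/4$. Integration by parts in $\theta$ bounds the matrix elements of $T$: for every $m$,
$$|T_{l'l}|\le C_m(1+|l'-l|)^{-m}\qquad\text{if }|l'-l|\ge|l|/2 .\tag{8}$$

Call an operator *smoothing* if its matrix elements are $O((1+|l|+|l'|)^{-m})$ for all $m$, uniformly in $h$. Let $\Pi$ be the projection on $l\ge0$. By (8), $[\Pi,T]$ is smoothing. So are $KT$ and $TK$ whenever $K$ is smoothing.

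Taylor expansion of (7) gives the formal series
$$\hat T=e^{i\alpha}\sum_jh^jP_j(\theta,D_\theta)\,\mathcal R,\qquad \mathcal R=e^{-i\omega D_\theta}.$$
Here $P_j$ is a differential operator of order at most $2j$, and $P_0=c_0(\theta,0)$. Because $\omega$ is Diophantine, the equation $f(\theta)-f(\theta-\omega)=f_1(\theta)$ has a smooth solution for every smooth $f_1$ of mean zero.

Apply this first to $\log P_0$ minus its mean. Conjugation by $e^f$ then makes $P_0$ constant. Next, conjugation by $1+h^jG_j$, with $G_j$ a differential operator, leaves the lower orders unchanged and adds $P_0(\mathcal RG_j\mathcal R^{-1}-G_j)$ to $P_j$. We can therefore make the coefficients of $P_j$ constant, one order after another.

We obtain an invertible formal series $G$ of differential operators such that $G^{-1}\hat TG$ commutes with $\Pi$. The commutator of $\Pi$ with a differential operator is smoothing. So
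$$G\Pi G^{-1}=\Pi+[G,\Pi]G^{-1}=\Pi+\sum_{j\ge0}h^jK_j$$
has smoothing coefficients $K_j$, and it commutes with $\hat T$.

Put $A_C=\Pi+\sum_{j<N}h^jK_j$. The commutator $[A_C,T]$ is smoothing, so its matrix elements with $\max(|l|,|l'|)>h^{-1/4}$ contribute $O(h^\infty)$ to its norm. For $|l|\le h^{-1/4}$, the Taylor remainder of order $N$ in (7) is $O(h^N(1+|l|)^{2N})=O(h^{N/2})$, with all its $\theta$-derivatives. In the products with the $K_j$, larger intermediate indices are negligible. The formal identity therefore makes the remaining elements $O(h^{N/2})$, and
$$\|[A_C,T]\|=O(h^{N/2-1}).$$
Also $A_C$ is bounded. It is microlocally 1 on $I>0$ and 0 on $I<0$, because smoothing operators are microlocalized at $I=0$.

**Step 3: gluing.** Put $W_i=M^iW$ for $0\le i<r$, and use $W_iA_CW_i^{-1}$ near $B^iC$. Do the same for each cycle of curves in $\partial D$.

Let $\chi_0$ be a cutoff with small support, equal to 1 near 0. The pseudodifferential operator $1-\sum W_i\chi_0(hD_\theta)W_i^{-1}$ vanishes microlocally near $\partial D$. Let $A_0$ be its part in $D$, and set
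$$A=A_0+\sum W_i\,\chi_0(hD_\theta)A_C\,W_i^{-1},$$
where the sums run over all the boundary curves. Then $A$ is bounded, microlocally 1 in $D$, and microlocally 0 outside $\bar D$.

Away from $\partial D$ we have $[A,M]=O(h^\infty)$, since $D$ is invariant. Near $B^iC$ the same holds by construction for $i<r-1$. Near $B^{r-1}C$ the commutator is $O(h^N)$ by Step 2.

By (6), the function $\psi=A\varphi_u$ therefore satisfies $\mathcal F\psi=O(h^N)$ in $L^2$. This also holds uniformly in $\vartheta$, since the derivatives are polynomially bounded. As $\psi$ is microlocalized in $\bar D$, we may change it by $O(h^\infty)$ so that its Fourier series in $s$ has only frequencies of modulus at most $(1-\delta)k$. Here $\delta>0$ is fixed.

**Step 4: back to the interior.** Let $\Gamma(x)=\frac i4H_0^{(1)}(k|x|)$, and define
$$v_0(x)=\mp k\int_{\partial\Omega}\mathcal B_y\Gamma(x-y)\,\psi\,ds,$$
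with the upper sign in (R) and the lower sign in (D). We claim that $v_0$ and its derivatives up to order three are $O(h^N)$ outside $\Omega$, uniformly up to the wall.

Given an exterior point $x$, put the origin at the nearest boundary point and the second axis along the outer normal. Then $x=(0,x_2)$ with $x_2>0$, and $y_2\le0$ on $\partial\Omega$. The plane wave expansion of $\Gamma$ gives
$$v_0(x)=\mp\frac{ik}{4\pi}\int_{\mathbb R}e^{i\zeta_2x_2}F_\psi(\eta,\zeta_2)\,\frac{d\eta}{\zeta_2},\qquad \zeta_2=\sqrt{k^2-\eta^2},\quad{\rm Im}\,\zeta_2\ge0 .$$
It suffices to show that $F_\psi=O((k+|\eta|)^{-N})$ on this contour. For $|\eta|\le k$ this is Step 3.

Next let $|\eta|>k$ and $|\zeta_2|\ge L\log k$, with $L$ large. Take a short arc around the origin on which $|dy_1/ds|\ge1-\delta/2$, and split the integral defining $F_\psi$ with a smooth cutoff.

- Away from the origin we have $y_2\le-c$, so the factor $|e^{-i\zeta\cdot y}|=e^{|\zeta_2|y_2}$ gives the bound.
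- On the arc, each Fourier mode of $\psi$ produces a phase with non-negative imaginary part. Its derivative has modulus at least $\delta|\eta|/2$, and its higher derivatives are $O(|\eta|)$. Integration by parts gives $O(|\eta|^{-\infty})$.

Finally let $|\eta|>k$ and $|\zeta_2|\le L\log k$. Then $\zeta=k\,e(\vartheta)$ with $|{\rm Im}\,\vartheta|\le Lh\log k$. The entire periodic function $F_\psi(k\,e(\vartheta))$ is $O(h^{N'})$ on the real axis, where $N'$ is the order reached in Step 3. It is $O(e^{Ck})$ on $|{\rm Im}\,\vartheta|=1$. The three lines theorem gives the bound $O(h^{N'/2-CL})$. We choose $N'$ after $L$, and the claim follows.

By the jump relations, the interior Cauchy data of $v_0$ are $(\psi,-\sigma\psi)$ in (R) and $(0,k\psi)$ in (D), up to $O(h^N)$ in $C^2$. Subtract a function of size $O(h^N)$ in $H^2(\Omega)$ so that the boundary condition holds exactly. The result $v_1$ satisfies $\|(\Delta+k^2)v_1\|=O(h^{N-2})$.

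Let $v$ be the orthogonal projection of $v_1$ on $V_k$. The spectral theorem and elliptic regularity give $\|v-v_1\|_{H^2}=O(h^{N-17})$. Hence $\varphi_v=A\varphi_u+O(h^{N-17})$, in $H^1$ for (R) and in $L^2$ for (D). Since $N$ is arbitrary, Lemma 2 follows. ∎

## 5 Discussions and conclusions

For every smooth table of positive curvature and almost every Robin coefficient, we have excluded mixing across all bands of rotational KAM tori and of convex bouncing ball tori. This includes the table $\lambda=0.15$ with exactly its own classical dynamics. The regular states condense on single tori, and their fraction is the classical one, as Berry–Robnik theory assumes. The zones between the tori carry their own states, whatever the motion inside them.

The estimate (4) does not conflict with the numerical power laws. Those also count states lying within the Husimi resolution of the border between the regular and chaotic sets, whereas (4) concerns regions a fixed distance apart.

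Three things are not proved.

First, we do not treat the Dirichlet spectrum of the individual table $\lambda=0.15$. Theorem 2 concerns almost every small perturbation of it, and does not cover the rotational tori. The obstacle is already visible in the disk, where all tori give the same value of $|\partial_nu|^2/k^2$ averaged along the wall, and this average is uniform. Taking $\sigma_0$ large approximates any finite part of the Dirichlet spectrum, but we cannot exchange this limit with $k\to\infty$.

Second, an island which is not a lens is separated only from the orbits that leave its shadow.

Third, we do not show that the irregular states become uniformly extended within a zone. That requires ergodic properties of the chaotic regions which are not known for these billiards.
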